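\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[teo]{Question}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\gt{\widetilde{g}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\Rm{\operatorname{Riem}}
\def\Vol{\operatorname{Vol}}

\title[Complete Hermitian Ricci-flat four-manifolds]{Classification of complete Hermitian Ricci-flat four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete Ricci-flat Hermitian surface with $W^+\not\equiv0$ always has finite energy, with no assumption at infinity, and that the only ALE example is the Eguchi--Hanson space. Combined with a theorem of M.~Li, this gives the full list of such manifolds: Kerr, Chen--Teo, Taub-bolt, Taub--NUT and Eguchi--Hanson.
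\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 53C21, 53C25, 53C55}

\section{Introduction}

The subject of this article is the class of complete Ricci-flat four-manifolds which are Hermitian, and the finiteness of their energy
$$
\int_M|\Rm_g|^2\,dV_g .
$$
All manifolds are smooth, connected and without boundary. We write $\Rm_g$ and $W^\pm$ for the Riemann tensor and for the two halves of the Weyl tensor. A Ricci-flat manifold $(M^4,g)$ is called \emph{Hermitian non-K\"ahler} if it carries an integrable orthogonal complex structure $J$ and $W^+\not\equiv0$ for the orientation induced by $J$. Recall that Ricci-flat K\"ahler surfaces have $W^+\equiv0$. The known complete examples are the Riemannian Kerr metrics (Schwarzschild included), the Chen--Teo metrics, the Taub-bolt metric, and the Taub--NUT and Eguchi--Hanson metrics with the orientation opposite to the hyperk\"ahler one.

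Aksteiner and Andersson \cite{AA} conjectured that there are no further asymptotically locally flat examples. Biquard and Gauduchon \cite{BG} proved this in the toric case, and M.~Li then obtained the following result.

\begin{teo}[\cite{Li2}]\label{t-li}
A complete Ricci-flat Hermitian non-K\"ahler manifold with finite energy and non-Euclidean volume growth is a Kerr, Chen--Teo, Taub-bolt or reversed Taub--NUT space.
\end{teo}

If the energy is finite and the volume growth is Euclidean, the manifold is ALE, i.e. asymptotic to a flat cone $\RR^4/\Gamma$ \cite{BKN}. A conjecture going back to Bando, Kasue and Nakajima predicts that simply connected Ricci-flat ALE four-manifolds are hyperk\"ahler for some orientation. In the Hermitian non-K\"ahler class it was verified by Li \cite{Li1} when $\Gamma\subset SU(2)$, and by Araneda and Lucietti \cite{AL} for toric metrics.

All these results assume finite energy, or more. In the K\"ahler case this is a real restriction, since Anderson, Kronheimer and LeBrun \cite{AKL} constructed complete hyperk\"ahler four-manifolds of infinite topological type. Two problems therefore stand in the way of a complete classification, and to our knowledge neither has been settled.

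\begin{quest}\label{q}
Does every complete Ricci-flat Hermitian non-K\"ahler manifold have finite energy? Is the Eguchi--Hanson space the only ALE one?
\end{quest}

We answer both parts affirmatively.

\begin{teo}\label{teo}
Let $(M^4,g,J)$ be a complete Ricci-flat Hermitian non-K\"ahler manifold. Then $M$ is simply connected, has finite topological type, and $\int_M|\Rm_g|^2\,dV_g<\infty$.
\end{teo}

\begin{teo}\label{t-ale}
If in addition $(M^4,g)$ has Euclidean volume growth, then it is an Eguchi--Hanson space with reversed orientation.
\end{teo}

Theorems \ref{t-li}, \ref{teo} and \ref{t-ale} together give the classification.

\begin{cor}\label{c-main}
Every complete Ricci-flat Hermitian non-K\"ahler four-manifold is a Kerr, Chen--Teo, Taub-bolt, reversed Taub--NUT or reversed Eguchi--Hanson space.
\end{cor}

No curvature bound, volume condition or topological hypothesis is imposed. Theorem \ref{t-li} is used only for Corollary \ref{c-main}.

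The strategy has features in common with the work of Catino, Mastrolia and Monticelli \cite{CMM} on critical metrics of $\int R_g^2\,dV_g$. There a curvature bound is removed from a rigidity theorem by rescaling the metric with a power of the curvature, which exposes a more rigid structure, and by proving that the rescaled metric is complete through the second variation along its minimizing geodesics. The geodesic argument originates with Fischer-Colbrie \cite{FC}, and a related conformal technique was used by Anderson \cite{An2} for stationary space-times.

In our setting the rescaling is Derdzi\'nski's \cite{De}. With $\xi$ a constant multiple of $|W^+|^{-1/3}$, the metric
\begin{equation}\label{e-conf}
\gt=\xi^{-2}g
\end{equation}
is K\"ahler, and $K=J\nabla\xi$ is a Killing field. The metric $\gt$ itself is not complete. What we prove is the completeness of the conformal metric $|K|^2g$ on the regular level sets of $\xi$. The main difficulty is to rule out gradient lines of $\xi$ that escape to infinity while $\xi$ stays bounded. A second conformal change, obtained by minimizing along the gradient lines, produces a metric of curvature at least $1$ transversally to $K$. The second variation formula then shows that the level sets are compact.

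Once $\xi$ is known to be proper, we count the zeros of $K$ and bound the energy by the Gauss--Bonnet and maximal function argument of Cheeger and Tian \cite{CT}. For Theorem \ref{t-ale} we integrate the Toda equation over the level sets and reach a Diophantine equation for the weights of $K$, which has no solution.

We do not know whether the Hermitian hypothesis in Theorem \ref{teo} can be relaxed to Wu's condition $\det W^+>0$; see \cite{Wu} for compact Einstein manifolds and \cite{BGL} for prescribed asymptotics.

Section \ref{s-conf} describes the structure given by \eqref{e-conf}, and Section \ref{s-compl} contains the completeness result. Theorems \ref{teo} and \ref{t-ale} are proved in Sections \ref{s-pr1} and \ref{s-pr2}.

\section{Conformal K\"ahler manifolds}\label{s-conf}

In the sequel $(M,g,J)$ is as in Theorem \ref{teo}, and geometric objects refer to $g$ unless otherwise indicated. We begin with the Riemannian Goldberg--Sachs theorem \cite{AG} and Derdzi\'nski's theorem \cite{De}, in the following form.

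\begin{lemma}\label{l-der}
There is a smooth nowhere vanishing function $s$ such that $W^+$ has eigenvalues $2s^3,-s^3,-s^3$. The metric $\gt=s^2g$ is K\"ahler with respect to $J$ and has scalar curvature $12s$. The field $J\nabla_{\gt}s$ is holomorphic, and is Killing for both $\gt$ and $g$.
\end{lemma}

\begin{cor}\label{c-pos}
The manifold $M$ is non-compact and $s>0$. The function $\xi:=1/s$ is unbounded, and with $N:=|\nabla\xi|^2$ it satisfies
\begin{equation}\label{e-xi}
\Delta\xi=\frac{2N}{\xi}+\frac{2}{\xi^2}.
\end{equation}
\end{cor}

\begin{proof}
The conformal law for the scalar curvature gives $\Delta s=-2s^4$, so $M$ is non-compact. If $s<0$, then $|s|$ is a positive solution of $\Delta v=2v^4$, and there is none on a complete manifold with nonnegative Ricci curvature \cite{CY}. Hence $s>0$, and \eqref{e-xi} follows. If $\xi$ were bounded, $\Delta\xi$ would have a positive lower bound, against the Omori--Yau maximum principle.
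\end{proof}

Let $K:=J\nabla\xi=-J\nabla_{\gt}s$, let $Z$ be its zero set, and put
$$
M_0:=M\setminus Z,\qquad \xi_0:=\inf_M\xi,\qquad Y_b:=\{\xi=b\}.
$$
Since $K$ is Killing, the components of $Z$ are points or surfaces with tangent space $\ker\nabla K$. In particular $M_0$ is connected. On $Z$ we have $\nabla K=J\nabla^2\xi$. Thus $\xi$ is a Morse--Bott function with countably many critical values, and its Hessian on $Z$ commutes with $J$. The two double eigenvalues $w_1,w_2$ of the Hessian are the \emph{weights} of $K$, that is, the angular speeds with which $K$ rotates the two eigenspaces. By \eqref{e-xi},
\begin{equation}\label{e-w}
w_1+w_2=\xi^{-2}\qquad\text{on }Z.
\end{equation}

For $x\in M_0$ we denote by
$$
t\mapsto\Phi_t(x),\qquad t\in(\ell(x),L(x)),
$$
the maximal integral curve of $\nabla\xi/N$ through $x$, parametrized so that $\xi(\Phi_t(x))=t$. We call it the \emph{flow line} of $x$. The function $\ell\ge\xi_0$ is upper semicontinuous and $L\le\infty$ is lower semicontinuous. Both are invariant under the flow $e^{\tau K}$ of $K$.

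The commuting fields $K$ and $\nabla\xi$ span a holomorphic foliation of $M_0$. A \emph{transversal at level $a$} is a small disc $D\Subset Y_a\cap M_0$, transverse to $K$ and parametrized by a holomorphic first integral $z=x_1+ix_2$ of this foliation. The map $(z,t,\tau)\mapsto e^{\tau K}\Phi_t(z)$ is a local diffeomorphism, and it pulls $g$ back to
\begin{equation}\label{e-g}
g=\frac{dt^2}{N}+N\theta^2+\frac{t^2\vp}{N}\,|dz|^2,\qquad\theta:=\frac{K^\flat}{N},
\end{equation}
for a positive function $\vp=\vp(z,t)$. The tensor $\vp|dz|^2$ does not depend on the choice of $z$. The next statement is Tod's form of the equations \cite{Tod}, and we recall its derivation. We write $\Delta_z$ for the flat Laplacian in $z$.

\begin{prop}\label{p-toda}
For $\ell(z)<t<L(z)$ we have
\begin{align}
\vp_t&=\frac{2\vp}{t^2N}>0,\label{e-mon}\\
\Delta_z\log\vp+(t^2\vp)_{tt}&=0.\label{e-toda}
\end{align}
\end{prop}

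\begin{proof}
From \eqref{e-g} we get $\Delta\xi=N(2/t+\vp_t/\vp)$, so \eqref{e-mon} is \eqref{e-xi}. With $s=1/t$,
$$
\gt=\frac{t^2}{N}\left(ds^2+s^2\vp|dz|^2\right)+\frac{N}{t^2}\,\theta^2 .
$$
LeBrun's formula \cite{Le} for the scalar curvature of a K\"ahler metric of this form gives
$$
\Delta_z\log\vp+(s^2\vp)_{ss}=-12s\,\frac{\vp}{N}=-6t\vp_t .
$$
Since $(s^2\vp)_{ss}=2\vp-2t\vp_t+t^2\vp_{tt}$, this is \eqref{e-toda}.
\end{proof}

\begin{lemma}\label{l-ext}
Set $\vp=0$ for $0<t\le\ell(z)$ and $\vp=+\infty$ for $t\ge L(z)$. Then $\vp:D\times(0,\infty)\to[0,\infty]$ is continuous, and nondecreasing in $t$.
\end{lemma}

\begin{proof}
Let $t_*\in(0,\infty)$ be one of $\ell(z)$, $L(z)$, and suppose that $\log\vp(z,t)$ stays bounded as $t\to t_*$. By \eqref{e-mon}, $\int dt/N$ converges at $t_*$, and hence so does the length $\int dt/\sqrt N$. So the flow line converges to a point of $M$. As an integral curve of $\nabla\xi$ it reaches that point in the finite time $\int dt/N$, so the point is not in $Z$. This contradicts maximality.

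Hence $\vp(z,\cdot)$ tends to $0$ at a positive lower endpoint and to $+\infty$ at a finite upper endpoint. Joint continuity follows from monotonicity in $t$ and continuity on the open set $\{\ell(z)<t<L(z)\}$.
\end{proof}

We now introduce the second conformal change.

\begin{prop}\label{p-env}
Let $D$ be a transversal at level $a\le b$, and define
\begin{equation}\label{e-h}
h(z):=\inf_{t>b}\frac{t^2\vp(z,t)}{(t-b)(t+2b)} .
\end{equation}
Then $h:D\to(0,\infty]$ is continuous, $h\ge\frac89\vp(\cdot,b)$, and $h(z)=\infty$ if and only if $L(z)\le b$. On the open set $\{h<\infty\}$,
\begin{equation}\label{e-curv}
-\Delta_z\log h\ge2h
\end{equation}
in the sense of distributions, i.e. $h|dz|^2$ has Gauss curvature at least $1$. Moreover, either $h\equiv\infty$ or $\log h$ is superharmonic on $D$.
\end{prop}

\begin{proof}
Let $k(t)=(t-b)(t+2b)$ and $m=t^2\vp/k$. The function $k/t^2$ attains its maximum $9/8$ at $t=4b$ and decreases afterwards. Hence $h\ge\frac89\vp(\cdot,b)$ and
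$$
\frac1h=\max_{b\le t\le4b}\frac{k(t)}{t^2\vp(\cdot,t)} .
$$
By Lemma \ref{l-ext} this is continuous, and it vanishes exactly where $L\le b$.

If $L(z_0)>b$, then $m(z_0,\cdot)$ attains its infimum at some $t_0\in(b,L(z_0))$. At $(z_0,t_0)$ we have $m_t=0$ and $m_{tt}\ge0$, so \eqref{e-toda} gives
$$
-\Delta_z\log m=(km)_{tt}\ge k''m=2h .
$$
Near $z_0$ the smooth function $\log m(\cdot,t_0)$ lies above $\log h$, with equality at $z_0$. Thus \eqref{e-curv} holds in the viscosity sense, and hence in the sense of distributions. Finally, $\log h$ is the increasing limit of the superharmonic functions $\min\{\log h,j\}$.
\end{proof}

\begin{lemma}\label{l-polar}
For every $b>\xi_0$ and every transversal $D$, the set of $z\in D$ whose flow line does not meet $Y_b$ is closed and polar.
\end{lemma}

\begin{proof}
Let $a$ be the level of $D$. The set in question is $\{L\le b\}$ if $b\ge a$, and $\{\ell\ge b\}$ if $b<a$. It is closed in both cases.

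By Proposition \ref{p-env}, $\{L\le b\}$ is polar as soon as it is not all of $D$. Hence $L=\sup_DL$ almost everywhere on $D$. As $M_0$ is connected, this value is the same for all transversals. It is then an upper bound for $\xi$, so it equals $+\infty$. This settles the first case.

For the second, rescale $z$ so that $y:=-\log\vp\ge1$ on $D\times(0,a]$. Take nonnegative $\eta\in C_c^\infty(D)$ and $\zeta\in C^\infty_c((0,a))$, and let $f_j=(1/y-1/j)_+$. By Lemma \ref{l-ext}, $f_j\eta^2\zeta$ has compact support in $\{\vp>0\}$, so we may use it to test the equation $\Delta_zy=(t^2\vp)_{tt}$. Since $0\le f_j\le1/y\le1$, $(f_j)_t\ge0$ and $(t^2\vp)_t\ge0$, integration by parts gives
$$
\int_{\{y<j\}}|\nabla_z\log y|^2\eta^2\zeta\le2\int_{\{y<j\}}|\nabla_z\log y|\,\eta|\nabla_z\eta|\,\zeta+\int\eta^2|\zeta'|\,(t^2\vp)_t .
$$
The last integral is finite because $\int_0^a(t^2\vp)_t\,dt\le a^2$. So the left-hand side is bounded independently of $j$.

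Consequently, for almost every $t\in(0,a)$, the functions $v_j=\min\{\log y(\cdot,t),j\}$ have uniformly bounded Dirichlet integral on each disc $D'\Subset D$. If $t>\inf_D\ell$, they are also uniformly bounded on some open subset of $D$. By the Poincar\'e inequality they are then bounded in $W^{1,2}_{loc}(D)$. Since $v_j=j$ on $\{\ell\ge t\}$, this set has zero capacity.

By monotonicity in $t$, the set $\{\ell\ge t\}$ is polar for every $t>\inf_D\ell$. As before, $\inf_D\ell$ is the almost everywhere value of $\ell$ and is the same for all transversals. It is therefore a lower bound for $\xi$, and so equals $\xi_0$.
\end{proof}

For $b>\xi_0$, let $S_b$ be the union of $Z$ and of the flow lines that do not meet $Y_b$. Polar sets in the plane have zero length, so we obtain the following.

\begin{cor}\label{c-small}
The set $S_b$ is closed and has zero three-dimensional Hausdorff measure. In particular, it does not disconnect any connected open subset of $M$. If $b$ is a regular value, then $Y_b$ is connected, being the image of $M\setminus S_b$ under the continuous map $\Phi_b$.
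\end{cor}

\section{Completeness of the conformal metric}\label{s-compl}

The closure $\TT$ of $\{e^{\tau K}\}$ in the isometry group preserves $J$ and $\xi$. Being the closure of a one-parameter subgroup, it is either a torus or isomorphic to $\RR$. \emph{In this section we assume that $\TT$ is a torus}; the other case is excluded in Section \ref{s-pr1}. We fix $o\in M$ and let $r$ be the distance from the compact orbit $\TT\cdot o$. It is a proper, invariant, $1$-Lipschitz function.

We record three facts.

\smallskip
\noindent(a) \emph{If $C$ is compact and $f\ge0$ is continuous, subharmonic and integrable on $M\setminus C$, then $f\to0$ at infinity.}

Indeed, the mean value inequality of Li and Schoen \cite{LS} gives $f(x)\le c\|f\|_{L^1}/\Vol B_{r(x)/2}(x)$ for large $r(x)$. The denominator diverges, by volume doubling and because $M$ has infinite volume.

\smallskip
\noindent(b) \emph{If $a$ is a regular value and $U\Subset Y_a$, then the flow lines through $U$ sweep out a finite volume in $\{\xi<a\}$.}

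Indeed, by \eqref{e-xi} the flow of $-\nabla\xi$ contracts the volume form at rate at least $2/a^2$ in that region.

\smallskip
\noindent(c) \emph{Let $D$ be a transversal and $c<b$. On the open set $\{\ell<c,\ b<L\}\subset D$, the function}
\begin{equation}\label{e-F}
F(z):=\int_c^br(\Phi_t(z))\,dt\qquad\text{\emph{satisfies}}\qquad|\nabla_zF|\le b^2\sqrt{b-c}\,\sqrt{\vp(z,b)}\quad\text{\emph{a.e.}}
\end{equation}

Indeed, $r$ is $K$-invariant, so \eqref{e-g} and \eqref{e-mon} give $|\nabla_z(r\circ\Phi_t)|^2\le t^2\vp/N=t^4\vp_t/2$. The claim follows from the Cauchy--Schwarz inequality.

\smallskip
For $C\subset M$, let $C_b^\downarrow$ be the set of all points $\Phi_t(x)$ with $x\in C\cap M_0$ and $b\le t\le\xi(x)$. Let $C_b^\uparrow$ be the corresponding set with $\xi(x)\le t\le b$.

\begin{lemma}\label{l-flow}
If $C$ is compact and $b>\xi_0$, then $C_b^\downarrow$ and $C_b^\uparrow$ are bounded.
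\end{lemma}

\begin{proof}
The statement is local in $C$, and we first reduce it to points of $M_0$. If $x_0\in Z$, the Morse--Bott property gives $N\ge c_0|\xi-\xi(x_0)|$ on some ball $B_{2\eps}(x_0)$. A piece of flow line in this ball along which $|\xi-\xi(x_0)|\le\delta$ has length at most $4\sqrt{\delta/c_0}$, which is less than $\eps$ for small $\delta$. So flow lines starting near $x_0$ stay in the ball until they meet $\overline{B}_{2\eps}(x_0)\cap\{|\xi-\xi(x_0)|=\delta\}$, a compact subset of $M_0$. It is therefore enough to treat a neighborhood of a point $x_0\in M_0$.

\medskip
\emph{The downward flow.} Moving $x_0$ slightly up along its flow line, we may assume that $a=\xi(x_0)$ is a regular value, that $a>b$, and that $C$ is a neighborhood of $x_0$ in $Y_a$. Fix $b'\in(\xi_0,b)$, and let $d$ be the distance from $\TT\cdot x_0$. This function is Lipschitz and $K$-invariant, so by Lemma \ref{l-polar} the set $d(Y_a\cap S_{b'})$ has measure zero. Choose $\rho>0$ outside it, and set
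$$
U=Y_a\cap\{d<\rho\},\qquad U'=Y_a\cap\{d=\rho\},\qquad\mathcal W=\{\Phi_t(x):x\in U',\ b'\le t\le a\}.
$$
All flow lines through $U'$ reach $Y_{b'}$. Hence $\mathcal W$ is compact, and so is $C_0=\mathcal W\cup U\cup U'$.

Let $O=\{b'<\xi<a\}\setminus\mathcal W$. On $O\setminus S_a$ the map $\Phi_a$ is continuous and avoids $U'$, so the indicator function of $\Phi_a^{-1}(U)$ is locally constant there. By Corollary \ref{c-small} it extends to a locally constant function $\chi$ on $O$. Define
$$
f=(\xi-b')\chi\quad\text{on }O,\qquad f=0\quad\text{on the rest of }M\setminus C_0 .
$$
This function is continuous along $Y_{b'}\setminus C_0$, and it vanishes near every point of $Y_a\setminus C_0$. By \eqref{e-xi} it is subharmonic where it is positive. So it is continuous and subharmonic on $M\setminus C_0$, and it is integrable by (b). By (a), $f\to0$ at infinity. Since $f\ge b-b'$ on $U_b^\downarrow\setminus C_0$, the set $U_b^\downarrow$ is bounded.

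\medskip
\emph{The upward flow.} Let $D$ be a transversal through $x_0$, at level $a>\xi_0$. We may assume $b>a$. Let $h$ be the function \eqref{e-h} with $b+1$ in place of $b$. By Proposition \ref{p-env} and Lemma \ref{l-polar}, $u=\log h$ is superharmonic on $D$, and is finite outside the closed polar set $E=\{L\le b+1\}$.

The Riesz measure $\nu=-\Delta_zu$ is locally finite and $\nu\ge2h$, so $h\in L^1_{loc}(D)$. If $\alpha$ is the mass of $\nu$ at the point $z_0$ corresponding to $x_0$, then $h\ge c|z-z_0|^{-\alpha/2\pi}$ near $z_0$. Therefore $\alpha<4\pi$. After shrinking $D$ we have $\nu(D)<4\pi$, and the Brezis--Merle inequality \cite{BM} gives $h\in L^p_{loc}(D)$ for some $p>1$.

By (c), the function $F=\int_b^{b+1}r(\Phi_t(\cdot))\,dt$ is locally Lipschitz on $D\setminus E$ and satisfies $|\nabla_zF|\le c\sqrt h\in L^{2p}_{loc}(D)$. Almost every line parallel to a coordinate axis misses $E$, so $F\in W^{1,2p}_{loc}(D)$. By Morrey's embedding, $F\le A$ on $D'\setminus E$ for some smaller disc $D'\ni z_0$ and some constant $A$.

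Thus the flow line of every $z\in D'\setminus E$ meets the compact set $\{r\le A\}$ at some level in $[b,b+1]$. Its part between the levels $a$ and $b$ then lies in $\{r\le A\}_a^\downarrow$, which is bounded by the first half of the proof. Since $D'\setminus E$ is dense in $D'$, the set $(D')_b^\uparrow$ is bounded. The claim for a neighborhood of $x_0$ follows from the $K$-invariance of $r$.
\end{proof}

If $b$ is a regular value, let $h_0:=\vp(\cdot,b)|dz|^2$ on $Y_b$. By \eqref{e-g}, $h_0$ is the part of $b^{-2}|K|^2g$ orthogonal to $K$.

\begin{prop}\label{p-compl}
Let $b>\xi_0$ be a regular value. There is a proper, locally Lipschitz, $\TT$-invariant function $F:Y_b\to[0,\infty)$ such that $|dF(v)|\le c\,|v|_{h_0}$ almost everywhere, for some constant $c$. In particular, the conformal metric $|K|^2g$ is complete on $Y_b$.
\end{prop}

\begin{proof}
Fix $b'\in(\xi_0,b)$ and let $F=\int_{b'}^br(\Phi_t(\cdot))\,dt$ on $Y_b\setminus S_{b'}$. The gradient bound is (c). By Lemma \ref{l-polar}, the closed set $Y_b\cap S_{b'}$ has zero two-dimensional measure. So $F$ extends to a locally Lipschitz invariant function on $Y_b$, with the same bound.

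If $x\in Y_b\setminus S_{b'}$ and $F(x)<A$, then $x\in\{r\le A/(b-b')\}_b^\uparrow$, which is bounded by Lemma \ref{l-flow}. Such points are dense in $\{F<A\}$, and $Y_b$ is closed in $M$. Hence $F$ is proper.
\end{proof}

\section{Proof of Theorem \ref{teo}}\label{s-pr1}

\begin{proof}[Proof of Theorem \ref{teo}]
\emph{Step 1: the function $\xi$ is proper.} Suppose first that $\TT$ is a torus, and let $b>\xi_0$ be a regular value. We claim that $Y_b$ is compact.

Formula \eqref{e-h} defines a transverse metric $h|dz|^2=e^{2w}h_0$ on $Y_b$, where $w$ is finite, continuous and $\TT$-invariant, and $e^{2w}\ge8/9$. Let $\kappa_0$ be the Gauss curvature of $h_0$, and let $\Delta_0$ be the Laplacian of $\theta^2+h_0$. On invariant functions $\Delta_0$ coincides with the Laplacian of $h_0$. So \eqref{e-curv} reads
\begin{equation}\label{e-k}
\kappa_0-\Delta_0w\ge e^{2w}
\end{equation}
in the sense of distributions.

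Assume by contradiction that $Y_b$ is non-compact, and let $F$ be as in Proposition \ref{p-compl}. Fix $x_0\in Y_b$ and $A>F(x_0)$. The set $\Omega=\{F<A\}$ is invariant and relatively compact, and $\partial\Omega\ne\emptyset$ because $Y_b$ is connected.

We smooth $w$ near $\overline\Omega$. Multiply it by an invariant cutoff function, and apply for a short time the Dirichlet heat semigroup of $\Delta_0$ on a larger invariant domain. The heat kernel is positive and invariant, and it tends to zero with all derivatives off the diagonal. So \eqref{e-k} is preserved near $\overline\Omega$ up to an arbitrarily small error. We obtain a smooth invariant function $w'$ such that $h'=e^{2w'}h_0$ satisfies $h'\ge\frac12h_0$ and has Gauss curvature $\kappa'\ge\frac12$ near $\overline\Omega$.

Let $\gamma$ be a shortest curve in $\overline\Omega$ from $\TT\cdot x_0$ to $\partial\Omega$ for the metric $\theta^2+h'$, and let $\Lambda$ be its length. Any curve can be made orthogonal to $K$ by sliding it along the orbits of $K$. This does not change its $h'$-length, and it keeps its endpoints in the two invariant sets. Hence $\gamma$ is orthogonal to $K$ and minimizes the $h'$-length. Locally this is the length of the projection to the surface of $K$-orbits, so the second variation formula gives
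$$
\int_0^\Lambda\left((\psi')^2-\kappa'\psi^2\right)d\sigma\ge0\qquad\text{whenever }\psi(0)=\psi(\Lambda)=0 .
$$
Choosing $\psi=\sin(\pi\sigma/\Lambda)$ we get $\Lambda\le\sqrt2\,\pi$. Therefore $A-F(x_0)\le2\pi c$, with $c$ as in Proposition \ref{p-compl}. This is absurd for large $A$, and the claim is proved.

By (b) and Corollary \ref{c-small}, the set $\{\xi<b\}$ has finite volume. Its indicator function is harmonic outside the compact set $Y_b$, so (a) shows that $\{\xi\le b\}$ is compact. Since $b$ can be taken arbitrarily large, $\xi$ is proper. In particular it attains its minimum, so $Z\ne\emptyset$.

Suppose now that $\TT\cong\RR$. Then $\TT$ acts properly, hence freely, and $K$ has no zeros. The quotient of $M$ by $\mathbb Z\subset\TT$ satisfies the hypotheses of the theorem, and on it $K$ generates a circle. By what we have just proved, $K$ has a zero, a contradiction. Thus $\TT$ is always a torus.

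\medskip
\emph{Step 2: the set $Z$ is compact.} By \eqref{e-w}, each component of $Z$ has index $0$ or $2$. Those of index $2$ are isolated points, which we call \emph{saddles}. Their weights are $(-p,q)$ with $0<p<q$ and $q-p=\xi^{-2}$. Since the regular level sets are connected, only one component $Z_0$ has index $0$. It is the set of minima of $\xi$, and it is a point or a compact complex curve.

We use a standard observation.
\begin{itemize}
\item[$(*)$] \emph{Let $S$ be a smooth $K$-invariant rational curve joining two isolated zeros, on which $K$ rotates with angular speed $w$. Then the weights normal to $S$ at the two zeros differ by an integer multiple of $w$.}
\end{itemize}
Indeed, $e^{2\pi K/w}$ fixes $S$ pointwise, and the complex determinant of its differential is a holomorphic function on $S$, hence a constant.

The descending manifold of a saddle with weights $(-p,q)$ is a smooth complex disc on which $K$ rotates with speed $p$. Its flow lines are permuted by $K$, so they all descend to the same zero. Suppose that this zero is another saddle, with weights $(-p',q')$. Then the disc and the ascending manifold of the lower saddle form a smooth sphere. So $q'=p$, and $(q+p')/p\in\mathbb Z$ by $(*)$. But $q>p$, and $q-p<q'-p'=p-p'$ by \eqref{e-w}. Thus $1<(q+p')/p<2$, which is impossible. Hence every saddle descends to $Z_0$.

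If the flow of $K$ is periodic, all weights lie in a discrete subgroup of $\RR$. Then $\xi$ is bounded on $Z$ by \eqref{e-w}, and $Z$ is compact.

If the flow is not periodic, then $Z_0$ is a point whose weights have irrational ratio, because an isometry is determined by its differential at a fixed point. Near this point the only closed orbits of $K$ lie on the two coordinate axes. So there are at most two saddles, and again $Z$ is compact.

If $Z_0$ is a curve, its weights are $(\xi_0^{-2},0)$ and the flow has period $2\pi\xi_0^2$. At a saddle, $\xi^{-2}$ would be a positive multiple of $\xi_0^{-2}$, whereas $\xi>\xi_0$. So there are no saddles, and $Y_b$ is a circle bundle over $Z_0$. Integrating \eqref{e-k} shows that $Z_0$ is a sphere.

In all cases, $M$ is obtained from a ball, or from a disc bundle over $S^2$, by attaching finitely many $2$-handles and an open collar. Hence $M$ is simply connected and has finite topological type.

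\medskip
\emph{Step 3: the energy is finite.} We follow the method of \cite{CT}, and use two known results.
\begin{itemize}
\item[(A)] (Cheeger--Gromov \cite{CG}.) \emph{Let $(M^4,g')$ be complete with $|\mathrm{sec}|\le1$, let $X\subset M$, and let $X_1$ be the unit tubular neighborhood of $X$. There is a domain $X\subset U\subset X_1$ whose boundary is smooth, has second fundamental form bounded by a universal constant $c$, and has volume at most $c\Vol(X_1\setminus X)$. The domain can be chosen invariant under the isometries preserving $X$.}
\item[(B)] (\cite{An1}; see also \cite[Section 1]{CT}.) \emph{There is a universal $\eps_0>0$ such that, on a complete Ricci-flat four-manifold, if the average of $|\Rm|^2$ over $B_{2m}(x)$ is at most $\eps_0m^{-4}$, then $|\Rm|\le m^{-2}$ on $B_m(x)$.}
\end{itemize}
Statement (B) involves the average, and it needs no lower volume bound.

Choose $o\in Z_0$. This point is fixed by $\TT$, so the balls $B_\rho=B_\rho(o)$ are invariant. Set $\mathcal E(\rho)=\int_{B_\rho}|\Rm|^2$. Let $\rho$ be so large that $Z\subset B_\rho$, let $\rho\le\rho_1<\rho_2\le2\rho$, and put $\delta=\rho_2-\rho_1$. The constants below do not depend on $\rho$, $\rho_1$ or $\rho_2$. The function
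$$
\mu(x)=\sup\{m\le\delta:\ |\Rm|\le m^{-2}\text{ on }B_m(x)\}
$$
is positive, invariant and $1$-Lipschitz. Smooth it with a partition of unity at scale $\mu$, average over $\TT$, and multiply by a small constant. This gives a smooth invariant function $\lambda$ with
$$
C^{-1}\mu\le\lambda\le\mu/20,\qquad|\nabla\lambda|\le1/2,\qquad|\nabla^2\lambda|\le C/\lambda,
$$
for which the complete metric $g'=\lambda^{-2}g$ has $|\mathrm{sec}|\le1$.

For $t\in[\rho_1,\rho_1+\delta/4]$, let $U_t$ be the invariant domain given by (A) for $g'$ and $X=\overline B_t$. The field $K$ is tangent to $\partial U_t$ and does not vanish there, so $\chi(U_t)=\chi(Z)$. In the metric $g$, along $\partial U_t$ the second fundamental form is at most $C/\lambda$ and $|\Rm|\le\lambda^{-2}$. Moreover, $X_1\setminus X\subset\{t<r\le t+2\lambda\}$. The Chern--Gauss--Bonnet formula for $(U_t,g)$ thus yields
$$
\mathcal E(\rho_1)\le C+C\Vol_{g'}(\partial U_t)\le C+C\int_{\{t<r\le t+2\lambda\}}\lambda^{-4}\,dV_g .
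$$
Averaging in $t$, we obtain
\begin{equation}\label{e-gb}
\mathcal E(\rho_1)\le C+\frac C\delta\int_{B_{\rho_1+\delta/2}}\mu^{-3}\,dV_g .
\end{equation}

Let $\mathcal M$ be the centered maximal function of $|\Rm|^2\mathbf 1_{B_{\rho_2}}$. At a point of $B_{\rho_1+\delta/2}$ where $\mu\le\delta/8$, the conclusion of (B) fails for $m=2\mu$, and therefore $\mathcal M\ge\eps_0(2\mu)^{-4}$. So $\mu^{-3}\le C\delta^{-3}+C\mathcal M^{3/4}$ on $B_{\rho_1+\delta/2}$.

By the Bishop--Gromov theorem, the measure is doubling and $\Vol B_{2\rho}\le C\rho^4$. The weak $L^1$ bound for the maximal function then gives
$$
\int_{B_{2\rho}}\mathcal M^{3/4}\le C(\Vol B_{2\rho})^{1/4}\,\mathcal E(\rho_2)^{3/4}\le C\rho\,\mathcal E(\rho_2)^{3/4}.
$$
Inserting these estimates in \eqref{e-gb} and using Young's inequality, we find
$$
\mathcal E(\rho_1)\le\frac12\,\mathcal E(\rho_2)+\frac{C\rho^4}{(\rho_2-\rho_1)^4}\qquad\text{for all }\rho\le\rho_1<\rho_2\le2\rho .
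$$
We iterate this along $\rho_i=2\rho-(9/10)^i\rho$, $i\ge0$. Since $(10/9)^4<2$, we get $\mathcal E(\rho)\le C$. Letting $\rho\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t-ale}}\label{s-pr2}

\begin{proof}[Proof of Theorem \ref{t-ale}]
By Theorem \ref{teo} and \cite{BKN}, $M$ is ALE of order four, with group $\Gamma$, and $|\Rm|=O(r^{-6})$. Here $r$ is the distance from $o\in Z_0$. Since $|W^+|$ is a constant multiple of $\xi^{-3}$, we have $\xi\ge cr^2$, and hence
\begin{equation}\label{e-vol}
V(t):=\Vol\{\xi\le t\}=O(t^2).
\end{equation}

\medskip
\emph{Step 1: the flow of $K$ is periodic.} Every Killing field $X$ in the Lie algebra of $\TT$ vanishes at $o$ and satisfies $|\nabla^2X|\le C|\Rm||X|$. Integration along minimizing geodesics from $o$ gives $|X|\le Cr$ and $|\nabla X|\le C$. So, along a sequence of blow-downs, the actions of $\TT$ converge to an isometric action on $(\RR^4\setminus\{0\})/\Gamma$ which preserves the radius.

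The limit action is effective. Indeed, for large scales its kernel acts on a rescaled annulus of $M$ by isometries uniformly $C^1$-close to the identity. The kernel therefore has a fixed point, by the center of mass construction. Its isotropy representation there is a subgroup of $O(4)$ close to the identity, hence trivial.

The form $dK^\flat=\pm\,dd^c\xi$ is of type $(1,1)$, and it is closed and co-closed because $g$ is Ricci-flat. Its self-dual part is thus a closed multiple of the K\"ahler form $\widetilde\omega$ of $\gt$, and so a constant multiple. Its $g$-norm is $C\xi^{-2}$, which tends to $0$. The limit of $K$ is then a linear field on $\RR^4$ with anti-self-dual matrix, and such a field has periodic flow. Since the limit action is effective, the flow of $K$ is periodic too.

Rescaling $g$, we may assume that the minimal period is $2\pi$. The weights at each isolated zero are then coprime integers.

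\medskip
\emph{Step 2: the flux of $\nabla\xi$.} Let
$$
I(t):=\frac1{2\pi}\int_{Y_t}|\nabla\xi|=\int_{Y_t/\TT}t^2\vp\,dx_1dx_2 .
$$
At regular values, \eqref{e-toda} and the Gauss--Bonnet formula for the orbifold metric $\vp|dz|^2$ give
\begin{equation}\label{e-I}
I''(t)=4\pi\chi_{\rm orb}(Y_t/\TT).
\end{equation}
Also $I(t)\to0$ as $t\to\xi_0$, and $2\pi I'(t)=\int_{Y_t}\Delta\xi/|\nabla\xi|$. The part of $Y_t$ within distance $\eps$ of an isolated zero contributes $O(\eps^2)$ to this integral, uniformly in $t$. Hence $I$ is $C^1$ across the saddles, and $I'(\xi_0)=0$ if $Z_0$ is a point.

For large $t$, \eqref{e-I} gives $I(t)=a_2t^2+a_1t+a_0$. By \eqref{e-g} and \eqref{e-mon},
\begin{equation}\label{e-V}
V'(t)=\pi t^4\left(I/t^2\right)'=-\pi(a_1t^2+2a_0t).
\end{equation}
Comparing with \eqref{e-vol}, we conclude that $a_1=0$.

\medskip
\emph{Step 3: the set $Z_0$ is not a point.} Suppose that it is, with weights $1\le p\le q$, so that $\xi_0=(p+q)^{-1/2}$. Let $(-p_j,q_j)$ be the weights of the saddles, and put $d_j=q_j-p_j$. The $j$-th saddle lies at level $\xi_j=d_j^{-1/2}$, so $1\le d_j<p+q$.

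Just above $\xi_0$ we have $\chi_{\rm orb}=1/p+1/q$. Crossing the $j$-th saddle replaces a point of order $p_j$ by one of order $q_j$. Therefore, for large $t$,
$$
\frac{I(t)}{2\pi}=\Big(\frac1p+\frac1q\Big)(t-\xi_0)^2-\sum_j\Big(\frac1{p_j}-\frac1{q_j}\Big)(t-\xi_j)^2 ,
$$
and the condition $a_1=0$ becomes
\begin{equation}\label{e-dio}
\frac{\sqrt{p+q}}{pq}=\sum_j\frac{\sqrt{d_j}}{p_jq_j}.
\end{equation}
If $p=q=1$, every term on the right equals $1/2$, while the left-hand side is $\sqrt2$. So $p<q$.

The descending manifold of the $j$-th saddle has isotropy of order $p_j$ and ends at $Z_0$. Thus either $p_j=1$, or this manifold is one of the two axes at $Z_0$ and $p_j\in\{p,q\}$. Each axis leads to at most one saddle.

A saddle with $p_j=1$ contributes
$$
\frac{\sqrt{d_j}}{d_j+1}\ge\frac{\sqrt{p+q-1}}{p+q}
$$
to \eqref{e-dio}. If $p\ge2$, then $pq\ge p+q+1$, and a single such term exceeds the left-hand side. If $p=1$, two such terms exceed it, because $4q^3>(q+1)^3$ for $q\ge2$. In both cases we conclude that there is at most one saddle with $p_j=p$, at most one with $p_j=q$, and no other.

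For a saddle with $p_j=q$, observation $(*)$ gives $d_j\equiv p\pmod q$, so $d_j=p$. For a saddle with $p_j=p$ we write $d=d_j$, which is coprime to $p$. Then \eqref{e-dio} reads
\begin{equation}\label{e-dio2}
\frac{\sqrt{p+q}}{q}-\eps_2\,\frac{p\sqrt p}{q(p+q)}=\eps_1\,\frac{\sqrt d}{p+d},\qquad\eps_1,\eps_2\in\{0,1\}.
\end{equation}
The left-hand side is positive, so $\eps_1=1$.

If $\eps_2=0$, then $(p+q)/q^2=d/(p+d)^2$. Both fractions are in lowest terms, so $d=p+q$, a contradiction.

If $\eps_2=1$, move the second term of \eqref{e-dio2} to the right and square. This shows that $pd$ is a perfect square. Hence $p=\alpha^2$ and $d=\beta^2$, and then $p+q=\gamma^2$ by \eqref{e-dio2}. Here $\alpha,\beta,\gamma$ are positive integers with $\beta<\gamma$, and $\alpha$ is coprime to both $\beta$ and $\gamma$. Equation \eqref{e-dio2} becomes
$$
\frac{\gamma^2+\alpha\gamma+\alpha^2}{\gamma^2(\gamma+\alpha)}=\frac{\beta}{\alpha^2+\beta^2}.
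$$
Again both fractions are in lowest terms. So $\beta=\gamma^2+\alpha\gamma+\alpha^2>\gamma$, a contradiction.

\medskip
\emph{Step 4: conclusion.} By Step 2 of Section \ref{s-pr1}, $Z_0$ is a sphere, $\xi_0=1$, and there are no saddles. Thus $\chi(M)=2$. From \eqref{e-I}, $I(1)=0$ and $a_1=0$ we get $I(t)=4\pi(t^2-1)$.

Up to signs, $\widetilde\omega=ds\wedge\theta+(\vp/N)\,dx_1\wedge dx_2$, and by \eqref{e-mon}
$$
\int_{Y_t/\TT}\frac\vp N\,dx_1dx_2=\frac{t^2}2\left(I/t^2\right)'=4\pi s .
$$
Since $d\widetilde\omega=0$, we obtain $\int_{Y_t/\TT}d\theta=\pm4\pi$. So $Y_t$ is a circle bundle of Euler number $\pm2$ over $S^2$, and $|\Gamma|=2$.

By \eqref{e-V}, $V'(t)=8\pi^2t$. Taking for $|W^+|^2$ the sum of the squares of the eigenvalues, we compute
$$
\int_M|W^+|^2=\int_1^\infty6t^{-6}\cdot8\pi^2t\,dt=12\pi^2 .
$$
On the other hand, the Chern--Gauss--Bonnet formula for Ricci-flat ALE spaces gives
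$$
\int_M\left(|W^+|^2+|W^-|^2\right)=8\pi^2\Big(\chi(M)-\frac1{|\Gamma|}\Big)=12\pi^2 .
$$
Hence $W^-\equiv0$. As $M$ is simply connected, it is hyperk\"ahler for the opposite orientation. A hyperk\"ahler ALE space with $\Gamma=\mathbb Z_2$ is an Eguchi--Hanson space, by Kronheimer's classification \cite{Kr}.
\end{proof}

\begin{rem}
By \cite{De}, an oriented Ricci-flat four-manifold on which $W^+\not\equiv0$ has a repeated eigenvalue at every point is Hermitian, possibly after passing to a double cover. Corollary \ref{c-main} therefore also classifies, up to such a cover, the complete Ricci-flat four-manifolds which are one-sided type D. The examples of \cite{AKL} show that the condition $W^+\not\equiv0$ cannot be dropped from Theorem \ref{teo}.
\end{rem}

\end{document}
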